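\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\G}{\ensuremath{\mathrm{G}_2}}
\newcommand{\ph}{\varphi}
\newcommand{\bph}{\bar\varphi}
\newcommand{\bg}{\bar g}
\newcommand{\OO}{\mathcal O}
\newcommand{\R}{\mathbb R}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\hk}{\mathbin{\lrcorner}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Scal}{Scal}
\numberwithin{equation}{section}

\begin{document}

\title{Hitchin's Volume and the Laplacian Flow\\ in the $C^0$ Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
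We prove that a torsion-free \G-structure on a closed $7$-manifold maximizes Hitchin's volume among all cohomologous closed \G-structures whose metrics are uniformly close to its own, and that it is the only such maximizer up to isotopy. No derivative is assumed to be small, and the $3$-forms themselves are not assumed to be close.

The proof shows that the Laplacian flow of any closed \G-structure with such a metric, in any cohomology class, exists for all time and converges to a torsion-free \G-structure. The initial torsion and curvature may be arbitrarily large.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

This paper concerns the sense in which a torsion-free \G-structure is a local maximum of volume. Hitchin~\cite{Hi} showed that, on a closed manifold, the torsion-free structures are the critical points of the volume on the set of positive $3$-forms in a cohomology class. He also showed that the second variation is negative definite transverse to the diffeomorphism orbits. The upward gradient flow is Bryant's Laplacian flow~\cite{Br}, for which short-time existence and uniqueness are due to Bryant and Xu~\cite{BX}. Lotay and Wei~\cite{LW} proved that the flow converges if it starts in the class of a torsion-free structure and is close to it together with sufficiently many derivatives. See also Xu and Ye~\cite{XY}.

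Neither the volume nor the positivity of a $3$-form involves any derivative. The natural topology for this variational problem is therefore the $C^0$ topology, and the basic question is whether a torsion-free structure is a local maximum in that topology. To our knowledge this has been open, even for the flat torus. The second variation does not answer it. It vanishes on an infinite-dimensional space, so it does not dominate the cubic remainder, and the slice theorem which removes these directions needs more than $C^0$ control.

We answer the question affirmatively, under a weaker hypothesis which involves only the metric. Theorem~\ref{maxthm} says that for each torsion-free $\bph$ on a closed manifold there is an $\eps>0$ such that every closed \G-structure $\ph$ satisfies
\begin{equation*}
\boxed{\;[\ph]=[\bph]\quad\text{and}\quad \|g_\ph-g_{\bph}\|_\infty\le\eps
\qquad\Longrightarrow\qquad \Vol(\ph)\le\Vol(\bph),\;}
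\end{equation*}
with equality only if $\ph$ is isotopic to $\bph$. This is deduced along with Theorem~\ref{flowthm}, which says that the condition on the metric alone forces the Laplacian flow of $\ph$ to exist for all time and to converge. Thus all the derivative hypotheses can be removed from the stability theorem of~\cite{LW}, together with the closeness of the forms and the condition on the class. Our $\eps$ depends on $\bph$ and is not explicit. We make no claim about global maximality.

There are two difficulties. First, a uniform bound on the metric gives no control of the torsion, and it allows $\ph$ to rotate through large angles (Remark~\ref{examplesrmk}). We show that closedness nevertheless forces $\ph$ to have small mean oscillation. This is an analogue of John's theorem on rotation and strain~\cite{Jo}. The rigidity behind it comes from the formula for the scalar curvature in terms of the torsion~\cite{Br,Ka}. We apply that formula to H\"older continuous forms by the commutator method of Constantin, E and Titi~\cite{CET}, which was used for a geometric rigidity problem in~\cite{CDS}. Compactness for closed \G-structures with fixed or smoothly converging metrics is studied by Pindiprolu~\cite{Pi}.

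Second, the flow must be controlled from data of small mean oscillation. We write the DeTurck trick of~\cite{BX} in a form whose principal part depends on $\ph$ only through its metric. The models here are the Ricci flow of $C^0$ metrics, due to Simon~\cite{Si}, Schn\"urer, Schulze and Simon~\cite{SSS}, and Koch and Lamm~\cite{KL}, and Wang's harmonic map flow with BMO data~\cite{Wa}. Our nonlinearity is an exact form, which lets us work with sup norms alone.

Section~\ref{reviewsec} recalls what we need about \G-structures. Section~\ref{oscsec} proves the oscillation estimate, and Section~\ref{flowsec} studies the flow. The main theorems are in Section~\ref{mainsec}. An appendix lists the parabolic estimates that we use.

\subsection{Notation and Conventions}

The manifold $M$ is closed, connected and $7$-dimensional, and $\bg$ is a fixed smooth metric on it. The connection $\nabla$, the coderivative $\delta$, the Laplacian $\Delta=d\delta+\delta d$ and all norms are those of $\bg$, unless they carry a subscript $\ph$. On $\R^7$ they are Euclidean. Repeated indices are summed, and forms are smooth unless we say otherwise. The letter $C$ denotes constants that depend only on the fixed background.

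By a cube we mean a closed cube in $\R^7$ with sides parallel to the axes, and $Q_r(x)$ has centre $x$ and side $2r$. We write $Q_r=Q_r(0)$. A form $\gamma$ on a cube $Q$ is regarded as a vector-valued function, with mean $\gamma_Q$. We set
\begin{equation*}
\osc(\gamma,Q)=\Big(\frac1{|Q|}\int_Q|\gamma-\gamma_Q|^2\Big)^{1/2},
\qquad
\omega(\gamma,Q)=\sup_{Q'\subset Q}\osc(\gamma,Q'),
\end{equation*}
where $Q'$ runs over cubes. To \emph{rescale} $\gamma$ is to replace this function by $y\mapsto\gamma(x+ry)$. Rescaling preserves closedness.

\section{Closed \G-structures}\label{reviewsec}

This section collects standard material from~\cite{Br,Joy,Ka}. We use the orientation convention of~\cite{Br}.

\subsection{Positive $3$-forms}

The positive $3$-forms on $\R^7$ make up an open orbit of $\mathrm{GL}(7,\R)$, with stabilizer \G. A positive form $\ph$ determines, smoothly and equivariantly, a metric $g_\ph$, a volume form $\vol_\ph$, a star operator $*$, and the $4$-form $\psi=*\ph$. There are orthogonal splittings
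\begin{equation*}
\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{14},\qquad
\Lambda^3=\R\ph\oplus\Lambda^3_7\oplus\Lambda^3_{27},
\end{equation*}
with projections $\pi_l$. Here $\Lambda^2_7=\{V\hk\ph\}=\{*(\alpha\wedge\psi)\}$ and $\Lambda^3_7=\{*(\alpha\wedge\ph)\}$, for vectors $V$ and $1$-forms $\alpha$. For any $2$-form $\beta$,
\begin{equation}\label{twoformeq}
*(\beta\wedge\ph)=2\pi_7\beta-\pi_{14}\beta=3\pi_7\beta-\beta .
\end{equation}
The derivative of the map $\ph\mapsto\psi$ is (see~\cite{Hi} or~\cite[\S3.2]{Ka})
\begin{equation}\label{dpsieq}
\gamma\longmapsto *\big(\tfrac43\pi_1\gamma+\pi_7\gamma-\pi_{27}\gamma\big).
\end{equation}

Let $\OO_0$ be the set of positive forms on $\R^7$ that induce the Euclidean metric. It is an orbit of $\mathrm O(7)$, and its tangent space at $\sigma$ is the space $\Lambda^3_7$ of $\sigma$. Let $\pi_\sigma^\perp$ be the projection onto the orthogonal complement. Since $\OO_0$ is a compact submanifold,
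\begin{equation}\label{normaleq}
|\pi^\perp_\sigma(a-\sigma)|\le C\big(\dist(a,\OO_0)+|a-\sigma|^2\big)
\qquad\text{for }\sigma\in\OO_0,\ \dist(a,\OO_0)\le1.
\end{equation}

On a Riemannian manifold we write $\OO$ for the corresponding bundle, and $\dist(\cdot,\OO)$ for the distance in each fibre. If $g_\ph=\bg(A\,\cdot,A\,\cdot)$ with $A$ positive and symmetric, then $(A^{-1})^*\ph\in\OO$. Hence
\begin{equation}\label{disteq}
C^{-1}|g_\ph-\bg|\le\dist(\ph,\OO)\le C|g_\ph-\bg|
\end{equation}
whenever either quantity is small.

\subsection{Torsion, scalar curvature and volume}

A \G-structure is a positive $3$-form on a manifold. Its torsion forms are defined by
\begin{equation*}
d\ph=\tau_0\psi+3\tau_1\wedge\ph+*\tau_3,\qquad
d\psi=4\tau_1\wedge\psi+\tau_2\wedge\ph,
\end{equation*}
with $\tau_2\in\Lambda^2_{14}$ and $\tau_3\in\Lambda^3_{27}$. They determine the covariant derivative of $\ph$ in the metric $g_\ph$ linearly~\cite[\S2.3]{Ka}. In that metric,
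\begin{equation}\label{scaleq}
\Scal=12\,\delta\tau_1+\tfrac{21}8\tau_0^2+30|\tau_1|^2-\tfrac12|\tau_2|^2-\tfrac12|\tau_3|^2 .
\end{equation}
This is~\cite[(4.28)]{Br}. It is derived from the Bianchi identity for the torsion in~\cite[\S4.2]{Ka}.

\begin{lemma}\label{scallemma}
Let $\sigma$ be a \G-structure whose metric has nonnegative scalar curvature, and let $\chi\ge0$ be a compactly supported smooth function. Then, in the metric of $\sigma$,
\begin{equation*}
\int\chi\,|\nabla\sigma|^2\le C\int\big(\chi\,|d\sigma|^2+|d\chi|\,|d\sigma|\big).
\end{equation*}
\end{lemma}

\begin{proof}
The forms $\tau_0$, $\tau_1$ and $\tau_3$ are bounded by $C|d\sigma|$. To bound $\int\chi|\tau_2|^2$, multiply~\eqref{scaleq} by $\chi$ and integrate the first term by parts.
\end{proof}

If $\ph$ is closed, its only torsion form is $\tau=\tau_2=\delta_\ph\ph$, and $d\tau\wedge\psi=|\tau|_\ph^2\,\vol_\ph$. The first variation of $\vol_\ph$ in the direction $\gamma$ is $\frac13\gamma\wedge\psi$. So along the \emph{Laplacian flow} $\partial_t\ph=d\tau$, the volume $\Vol(\ph)=\int_M\vol_\ph$ satisfies
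\begin{equation}\label{voleq}
\frac{d}{dt}\Vol(\ph)=\frac13\int_M|\tau|_\ph^2\,\vol_\ph .
\end{equation}

\section{The oscillation of a closed \G-structure}\label{oscsec}

In this section we show that a closed form which stays near $\OO$ has small mean oscillation.

\subsection{Decay of small oscillation}

\begin{lemma}\label{linearlemma}
Let $\sigma\in\OO_0$, let $\gamma$ be a closed $3$-form on $Q_1$, and let $0<\theta\le\frac12$. Then
\begin{equation*}
\osc(\gamma,Q_\theta)\le C\theta\,\|\gamma\|_{L^2(Q_1)}+C\theta^{-7/2}\,\|\pi_\sigma^\perp\gamma\|_{L^2(Q_1)} .
\end{equation*}
\end{lemma}

\begin{proof}
Consider the constant coefficient operator $L=\pi_7\delta d$ on functions with values in the space $\Lambda^3_7$ of $\sigma$. Its symbol is the quadratic form $v\mapsto|\xi\wedge v|^2$. Suppose that $\xi\wedge*(\alpha\wedge\sigma)=0$ with $\xi$ and $\alpha$ nonzero. Then $\xi\hk(\alpha\wedge\sigma)=0$, that is,
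\begin{equation*}
\langle\xi,\alpha\rangle\,\sigma=\alpha\wedge(\xi\hk\sigma).
\end{equation*}
Wedging with $\alpha$ gives $\langle\xi,\alpha\rangle=0$, and so $\alpha\wedge(\xi\hk\sigma)=0$. This is impossible, because $\xi\hk\sigma$ has rank $6$. Hence $L$ is elliptic, uniformly for $\sigma\in\OO_0$.

Write $\gamma=v+e$ with $e=\pi_\sigma^\perp\gamma$, and extend $e$ by zero to $\R^7$. Since $d\gamma=0$, we have $Lv=-\pi_7\delta de$ inside $Q_1$. A Fourier multiplier of order zero gives a solution $v_1$ of the same equation on $\R^7$ with $\|v_1\|_{L^2}\le C\|e\|_{L^2}$. Then $v_2=v-v_1$ solves $Lv_2=0$ inside $Q_1$, so
\begin{equation*}
\sup_{Q_{1/2}}|\nabla v_2|\le C\|v_2\|_{L^2(Q_1)}\le C\|\gamma\|_{L^2(Q_1)}.
\end{equation*}
The lemma follows from $\gamma=v_2+(v_1+e)$.
\end{proof}

\begin{lemma}\label{decaylemma}
There are absolute constants $\vartheta\in(0,\frac14)$ and $\omega_0>0$ with the following property. Let $\ph$ be a closed $3$-form on $Q_r(x)$ with $\dist(\ph,\OO_0)\le\eps\le1$ and $\omega(\ph,Q_r(x))\le\omega_0$. Then
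\begin{equation*}
\omega(\ph,Q_{\vartheta r}(x))\le\vartheta^{3/4}\,\omega(\ph,Q_r(x))+C\eps .
\end{equation*}
\end{lemma}

\begin{proof}
Put $\omega=\omega(\ph,Q_r(x))$ and $\theta=2\vartheta$. If $Q_\rho(y)\subset Q_{\vartheta r}(x)$, then $Q'=Q_{\rho/\theta}(y)$ lies in $Q_r(x)$. Choose $\sigma\in\OO_0$ nearest to $\ph_{Q'}$, so that $|\ph_{Q'}-\sigma|\le\omega+\eps$. The John--Nirenberg inequality~\cite{JN} gives
\begin{equation*}
\Big(\frac1{|Q'|}\int_{Q'}|\ph-\sigma|^4\Big)^{1/4}\le C(\omega+\eps).
\end{equation*}
By~\eqref{normaleq}, the root mean square of $\pi_\sigma^\perp(\ph-\sigma)$ on $Q'$ is at most $C(\eps+\omega^2)$. We rescale $Q'$ to $Q_1$ and apply Lemma~\ref{linearlemma} to $\ph-\sigma$. This gives
\begin{equation*}
\osc(\ph,Q_\rho(y))\le C_1\theta\,(\omega+\eps)+C_1\theta^{-7/2}(\eps+\omega^2)
\end{equation*}
with $C_1$ absolute. Now choose $\vartheta$ so that $C_1\theta\le\frac12\vartheta^{3/4}$, and then $\omega_0$ so that $C_1\theta^{-7/2}\omega_0\le\frac12\vartheta^{3/4}$.
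\end{proof}

\subsection{Rigidity of limits}

The point of the exponent $\frac34$ is that it exceeds $\frac12$.

\begin{lemma}\label{limitlemma}
Let $U$ be a Riemannian $7$-manifold, not necessarily complete, with $\Scal\ge0$. Let $\ph_k$ be closed $3$-forms on $U$ with $\dist(\ph_k,\OO)\le\eps_k\to0$. Suppose that in every chart
\begin{equation}\label{campanatoeq}
\osc(\ph_k,Q_\rho(x))\le C(\rho^{3/4}+\eps_k)
\end{equation}
for small $\rho$, uniformly in $k$ and locally uniformly in $x$. Then a subsequence converges in $L^2_{\mathrm{loc}}$ to a parallel section of $\OO$.
\end{lemma}

\begin{proof}
We work on a compact subset of a chart. A subscript $\rho$ denotes convolution with an even mollifier $m_\rho$ supported in $Q_\rho$. Summing~\eqref{campanatoeq} over a grid of cubes of side comparable to $\rho$ gives
\begin{equation*}
\|\ph_k-(\ph_k)_\rho\|_{L^2}\le C(\rho^{3/4}+\eps_k).
\end{equation*}
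For fixed $\rho$ the forms $(\ph_k)_\rho$ are bounded in $C^1$. Hence a subsequence of $\ph_k$ converges in $L^2_{\mathrm{loc}}$. The limit $\ph$ is weakly closed, takes values in $\OO$, and satisfies $\osc(\ph,Q_\rho(x))\le C\rho^{3/4}$. By Campanato's criterion it is locally H\"older continuous with exponent $\frac34$.

Let $\Pi(x,a)$ be the point of $\OO_x$ nearest to $a$, and put $N(x,a)=a-\Pi(x,a)$. Both maps are smooth near $\OO$. Let $Z(x)=(x,\ph(x))$, so that $N\circ Z=0$ and $Z_\rho(x)=(x,\ph_\rho(x))$. For $y\in Q_\rho(x)$, Taylor's formula gives
\begin{equation*}
0=N(Z(y))=N(Z_\rho(x))+DN_{Z_\rho(x)}\big(Z(y)-Z_\rho(x)\big)+O(\rho^{3/2}).
\end{equation*}
We integrate this in $y$ against $(\partial_im_\rho)(x-y)$, which has integral zero and $L^1$ norm $O(\rho^{-1})$. The result is
\begin{equation*}
\partial_i(N\circ Z_\rho)=DN_{Z_\rho}(\partial_iZ_\rho)=O(\rho^{1/2}).
\end{equation*}
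Thus $\sigma^\rho=\ph_\rho-N\circ Z_\rho$ is a smooth section of $\OO$, and $d\sigma^\rho=O(\rho^{1/2})$ because $\ph_\rho$ is closed. By Lemma~\ref{scallemma}, $\nabla\sigma^\rho\to0$ in $L^2_{\mathrm{loc}}$. Since $\sigma^\rho\to\ph$ locally uniformly, $\nabla\ph=0$ weakly. So $\ph$ is smooth and parallel.
\end{proof}

\subsection{The oscillation estimate}

We can now show that the hypothesis on $\omega$ in Lemma~\ref{decaylemma} holds automatically.

\begin{prop}\label{johnprop}
There is an absolute constant $\eps_0>0$ such that every closed $3$-form $\ph$ on a cube $Q$ with $\dist(\ph,\OO_0)\le\eps_0$ satisfies $\omega(\ph,Q)\le\omega_0$.
\end{prop}

\begin{proof}
Otherwise there are counterexamples $\ph_k$ with $\dist(\ph_k,\OO_0)\le\eps_k\to0$. Each $\ph_k$ is uniformly continuous, so among the subcubes on which its oscillation is at least $\omega_0$ there is one of least side. Rescale that cube to $Q_1$. By minimality and continuity,
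\begin{equation}\label{minimaleq}
\osc(\ph_k,Q_1)=\omega(\ph_k,Q_1)=\omega_0 .
\end{equation}
Lemma~\ref{decaylemma} therefore applies on every subcube of $Q_1$. Iterating it about each interior point gives~\eqref{campanatoeq} in the interior of $Q_1$. By Lemma~\ref{limitlemma}, a subsequence converges in $L^2_{\mathrm{loc}}$ to a constant form. The $\ph_k$ are uniformly bounded, so the convergence holds in $L^2(Q_1)$. This contradicts~\eqref{minimaleq}.
\end{proof}

\begin{prop}\label{compactprop}
Suppose that $(M,\bg)$ has $\Scal\ge0$. Let $\ph_k$ be closed $3$-forms on $M$ with $\dist(\ph_k,\OO)\le\eps_k\to0$. There is an $r_0>0$ such that, for large $k$, in normal coordinates at any point,
\begin{equation}\label{manifoldosceq}
\omega(\ph_k,Q_r)\le C(r^{3/4}+\eps_k)\qquad\text{for }r\le r_0 .
\end{equation}
A subsequence converges in $L^2$ to a torsion-free \G-structure $\bph$ with metric $\bg$.
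\end{prop}

\begin{proof}
In normal coordinates we have $\dist(\ph_k,\OO_0)\le C(\eps_k+r^2)$ on $Q_r$. If $r_0$ is small and $k$ is large, Proposition~\ref{johnprop} gives $\omega(\ph_k,Q_{r_0})\le\omega_0$. Then Lemma~\ref{decaylemma} gives
\begin{equation*}
\omega(\ph_k,Q_{\vartheta r})\le\vartheta^{3/4}\omega(\ph_k,Q_r)+C(\eps_k+r^2)\qquad\text{for }r\le r_0,
\end{equation*}
and~\eqref{manifoldosceq} follows by iteration.

A cube $Q_\rho(x)$ in a fixed chart lies in a cube of comparable volume in normal coordinates at $x$. On it, the two sets of components of a form are related by a bounded matrix which is constant up to $O(\rho)$. So~\eqref{manifoldosceq} implies~\eqref{campanatoeq}, and Lemma~\ref{limitlemma} applies.
\end{proof}

\section{The Laplacian flow near a fixed metric}\label{flowsec}

Throughout this section $\bph$ is a torsion-free \G-structure with metric $\bg$. We write $P_t=e^{-t\Delta}$ for the heat semigroup on forms.

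\subsection{The gauged flow}

Let $\ph$ be any \G-structure, with metric $g$ and star operator $*$. We decompose its derivative under the \emph{background} connection into types with respect to $\ph$:
\begin{equation*}
\nabla_i\ph=f_i\,\ph+*(\alpha_i\wedge\ph)+\pi_{27}(\nabla_i\ph).
\end{equation*}
Here $\alpha_i=\ell_\ph(\nabla_i\ph)$, for a linear map $\ell_\ph:\Lambda^3\to\Lambda^1$ that depends smoothly and equivariantly on $\ph$. Put $f=f_i\,dx^i$ and $\beta=dx^i\wedge\alpha_i$, and define a vector field $V=V(\ph)$ by
\begin{equation*}
V\hk\ph=\tfrac73*(f\wedge\psi)+6\,\pi_7\beta .
\end{equation*}

\begin{lemma}\label{gaugelemma}
We have
\begin{equation}\label{gaugeeq}
\boxed{\;\delta_\ph\ph+V\hk\ph=g^{ij}\,\partial_j\hk\nabla_i\ph+2\beta .\;}
\end{equation}
The form $d\beta$ involves no second derivatives of $\ph$. When $\ph$ is near $\OO$,
\begin{equation}\label{dbetaeq}
|d\beta|\le C\big(|\nabla\ph|^2+|\ph-\bph|\big).
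\end{equation}
\end{lemma}

\begin{proof}
The map $\ph\mapsto\psi$ is equivariant under $\mathrm{GL}(7,\R)$, so the chain rule holds for any connection. By~\eqref{dpsieq},
\begin{equation*}
\nabla_i\psi=-*\nabla_i\ph+\tfrac73f_i\,\psi+2\,\alpha_i\wedge\ph .
\end{equation*}
We have $\delta_\ph\ph=-*d\psi=-*(dx^i\wedge\nabla_i\psi)$, and $*(dx^i\wedge*\gamma)=g^{ij}\partial_j\hk\gamma$ for any $3$-form $\gamma$. Hence
\begin{equation*}
\delta_\ph\ph=g^{ij}\,\partial_j\hk\nabla_i\ph-\tfrac73*(f\wedge\psi)-2*(\beta\wedge\ph),
\end{equation*}
and~\eqref{gaugeeq} follows from~\eqref{twoformeq}.

Let $\bar R$ be the curvature of $\bg$, acting on $3$-forms. Then
\begin{equation*}
d\beta=dx^k\wedge dx^i\wedge\Big(\big(D\ell_\ph(\nabla_k\ph)\big)(\nabla_i\ph)+\tfrac12\,\ell_\ph(\bar R_{ki}\cdot\ph)\Big).
\end{equation*}
Since $\bph$ is parallel, $\bar R_{ki}\cdot\ph=\bar R_{ki}\cdot(\ph-\bph)$. This proves~\eqref{dbetaeq}.
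\end{proof}

We study the system
\begin{equation}\label{floweq}
\boxed{\;\partial_t\ph+\Delta\ph=dF,\qquad
F=(g^{ij}-\bg^{ij})\,\partial_j\hk\nabla_i\ph+2\beta .\;}
\end{equation}
By~\eqref{disteq} and Lemma~\ref{gaugelemma}, its principal part differs from that of the heat equation by at most $C\dist(\ph,\OO)$. We fix $\kappa_0>0$ so small that, where $\dist(\ph,\OO)\le\kappa_0$, the system is strongly parabolic and Lemma~\ref{regularitylemma} holds. In that region
\begin{align}
|F|&\le C|\nabla\ph|,\label{Feq}\\
|dF|&\le C\big(\dist(\ph,\OO)\,|\nabla^2\ph|+|\nabla\ph|^2+|\ph-\bph|\big).\label{dFeq}
\end{align}

Along a solution, $d\ph$ satisfies the heat equation, so closed initial data remain closed. For closed $\ph$ we have $\Delta\ph=-d(\bg^{ij}\partial_j\hk\nabla_i\ph)$. By~\eqref{gaugeeq}, the system then reads
\begin{equation}\label{deturckeq}
\partial_t\ph=d(\tau+V\hk\ph)=d\tau+\mathcal L_V\ph .
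\end{equation}
This is the Laplacian flow up to diffeomorphisms.

\subsection{The initial data}

We measure an initial form $\ph_0$ by the quantity
\begin{equation*}
\eta(\ph_0)=\sup_{0<t\le1}\Big(\|\dist(P_t\ph_0,\OO)\|_\infty+\sqrt t\,\|\nabla P_t\ph_0\|_\infty+\sqrt t\,\|P_t\ph_0-\bph\|_\infty\Big).
\end{equation*}

\begin{lemma}\label{etalemma}
Let $\ph_k$ be closed $3$-forms with $\dist(\ph_k,\OO)\le\eps_k\to0$ and $\ph_k\to\bph$ in $L^2$. Then $\eta(\ph_k)\to0$.
\end{lemma}

\begin{proof}
Fix $x\in M$ and $r=\sqrt t\le r_0$, and use normal coordinates at $x$. Take the point of $\OO_0$ nearest to $(\ph_k)_{Q_r}$. Extend it to a form $\sigma$ on $M$ with constant coefficients on $Q_{r_0}$ and with $\|\sigma\|_{C^2}\le C$. Comparing the means of $\ph_k$ on successive cubes by~\eqref{manifoldosceq}, we find
\begin{equation*}
\frac1{|Q_{2^jr}|}\int_{Q_{2^jr}}|\ph_k-\sigma|\le C(j+1)\big((2^jr)^{3/4}+\eps_k\big)
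\qquad\text{for }j\ge0,\ 2^jr\le r_0 .
\end{equation*}
Also $|\ph_k-\sigma|\le C$ on all of $M$. Summing the Gaussian bound~\eqref{kerneleq} over dyadic shells gives
\begin{equation*}
|P_t(\ph_k-\sigma)|(x)+\sqrt t\,|\nabla P_t(\ph_k-\sigma)|(x)\le C(t^{3/8}+\eps_k).
\end{equation*}
From $P_t\sigma=\sigma-\int_0^tP_s\Delta\sigma\,ds$ and~\eqref{semigroupeq}, we get $\|P_t\sigma-\sigma\|_\infty\le Ct$ and $\|\nabla P_t\sigma\|_\infty\le C$. Moreover $\sigma(x)\in\OO_x$. So the expression in the definition of $\eta(\ph_k)$ is at most $C(t^{3/8}+\eps_k)$ for $t\le r_0^2$.

For each $t_1>0$, the $L^2$ convergence implies that $P_t\ph_k\to P_t\bph=\bph$ in $C^1$, uniformly for $t\in[t_1,1]$. Hence $\limsup_k\eta(\ph_k)\le Ct_1^{3/8}$ for every small $t_1$.
\end{proof}

\subsection{A uniform time of existence}

\begin{prop}\label{shortprop}
There is a $T_0\in(0,1]$ such that the following holds for all sufficiently small $\kappa>0$. If $\ph_0$ is closed and $\eta(\ph_0)\le\kappa^2$, then the solution of~\eqref{floweq} with initial value $\ph_0$ exists on $[0,T_0]$. On this interval it satisfies $\dist(\ph,\OO)\le\kappa_0$ and
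\begin{equation*}
\sqrt t\,\|\nabla\ph(t)\|_\infty\le\kappa,\qquad \|\ph(t)-P_t\ph_0\|_\infty\le C\kappa .
\end{equation*}
\end{prop}

\begin{proof}
The constants in this proof do not depend on $\kappa$ or $T_0$. Letting $t\to0$ in the definition of $\eta$ gives $\dist(\ph_0,\OO)\le\kappa^2$. Since $\ph_0$ is smooth, there is a maximal interval $[0,T)$, with $0<T\le T_0$, on which a smooth solution exists and satisfies
\begin{equation}\label{bootstrapeq}
\dist(\ph,\OO)\le\kappa_0,\qquad\sqrt t\,\|\nabla\ph\|_\infty\le\kappa .
\end{equation}
We show that both bounds hold with a factor $\frac12$ to spare. By Lemma~\ref{regularitylemma} the solution then continues past $T$, which forces $T=T_0$.

Duhamel's formula can be written in two ways:
\begin{equation}\label{duhameleq}
\ph(t)-P_t\ph_0=\int_0^t dP_{t-s}F(s)\,ds=\int_0^tP_{t-s}\,dF(s)\,ds .
\end{equation}
By the first form, together with~\eqref{Feq} and~\eqref{semigroupeq},
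\begin{equation*}
\|\ph(t)-P_t\ph_0\|_\infty\le C\kappa\int_0^t(t-s)^{-1/2}s^{-1/2}\,ds\le C\kappa .
\end{equation*}
It follows that
\begin{equation*}
\dist(\ph(t),\OO)\le C\kappa,\qquad \|\ph(t)-\bph\|_\infty\le\kappa^2t^{-1/2}+C\kappa .
\end{equation*}
For small $\kappa$ this improves the first bound in~\eqref{bootstrapeq}.

Lemma~\ref{regularitylemma} gives $\|\nabla^3\ph(t)\|_\infty\le Ct^{-3/2}$. Interpolating with~\eqref{bootstrapeq}, we obtain $\|\nabla^2\ph(t)\|_\infty\le C\kappa^{1/2}t^{-1}$. Hence~\eqref{dFeq} yields
\begin{equation*}
\|dF(s)\|_\infty\le C\big(\kappa^{3/2}s^{-1}+\kappa\big).
\end{equation*}
This bound is not integrable at $s=0$. We therefore use the first integrand of~\eqref{duhameleq} for $s\le\kappa t$, and the second for $s\ge\kappa t$:
\begin{align*}
\sqrt t\,\|\nabla\ph(t)\|_\infty
&\le\kappa^2+C\sqrt t\int_0^{\kappa t}\frac{\kappa\,ds}{(t-s)\sqrt s}
+C\sqrt t\int_{\kappa t}^t\frac{\kappa^{3/2}s^{-1}+\kappa}{\sqrt{t-s}}\,ds\\
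&\le C_2\,\kappa^{3/2}\log(1/\kappa)+C_2\,\kappa\,T_0 .
\end{align*}
Fix $T_0\le1$ with $C_2T_0\le\frac14$. For small $\kappa$ the right side is then at most $\kappa/2$.
\end{proof}

\subsection{Convergence}

\begin{prop}\label{longprop}
There is an $\eta_0>0$ such that, if $\ph_0$ is closed and $\eta(\ph_0)\le\eta_0$, then the solution of~\eqref{floweq} exists for all time. It converges exponentially in every $C^m$ to a torsion-free \G-structure $\ph_\infty\in[\ph_0]$. If $[\ph_0]=[\bph]$, then $\ph_\infty=\bph$.
\end{prop}

\begin{proof}
By Proposition~\ref{shortprop}, $\|\ph(T_0)-\bph\|_\infty$ is as small as we wish when $\eta_0$ is small. Lemma~\ref{regularitylemma} bounds all derivatives of $\ph(T_0)$. By interpolation, $\|\ph(T_0)-\bph\|_{C^2}$ is also as small as we wish. So is $\|\partial_t\ph(T_0)\|_{L^2}$, because $\bph$ is a stationary solution.

Since $\ell_{\bph}$ is parallel, the $2$-form $dx^i\wedge\ell_{\bph}(\nabla_i\ph)=d(\ell_{\bph}\,\ph)$ is exact. Subtracting twice this form from $F$, we can write~\eqref{floweq} as
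\begin{equation}\label{nearflow}
\partial_t\ph+\Delta\ph=d\big(a(\ph)\nabla\ph\big),
\end{equation}
where the coefficient $a$ is smooth and $a(\bph)=0$. We also recall that exact forms $v$ satisfy
\begin{equation}\label{hodgeeq}
\|v\|_{H^1}\le C\|\delta v\|_{L^2}.
\end{equation}

Let $\kappa_1<\min(1,\kappa_0/2)$ be small, and let $[T_0,T)$ be the maximal interval on which the solution exists with $\|\ph-\bph\|_{C^1}\le\kappa_1$. By Lemma~\ref{regularitylemma}, every $C^m$ norm of $\ph$ is bounded there, independently of $\ph_0$ and $T$. The form $v=\partial_t\ph$ is exact by~\eqref{deturckeq}, and
\begin{equation*}
\partial_tv+\Delta v=d\big(a(\ph)\nabla v+Da_\ph(v)\nabla\ph\big).
\end{equation*}
By~\eqref{hodgeeq}, we can fix $\kappa_1$ and $\lambda>0$ so that
\begin{equation*}
\frac12\frac d{dt}\|v\|_{L^2}^2\le-\|\delta v\|^2_{L^2}+C\kappa_1\|v\|_{H^1}\|\delta v\|_{L^2}\le-\lambda\|v\|_{L^2}^2 .
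\end{equation*}
Thus $\|v\|_{L^2}$ decays exponentially, and
\begin{equation*}
\|\ph(t)-\bph\|_{L^2}\le\|\ph(T_0)-\bph\|_{L^2}+\lambda^{-1}\|v(T_0)\|_{L^2}.
\end{equation*}
If $\eta_0$ is small enough, interpolation gives $\|\ph-\bph\|_{C^1}\le\kappa_1/2$ on $[T_0,T)$. Hence $T=\infty$. By interpolation again, $\ph(t)$ converges exponentially in every $C^m$ to a stationary solution $\ph_\infty\in[\ph_0]$.

By~\eqref{deturckeq}, the limit satisfies $d\tau+\mathcal L_V\ph_\infty=0$. The total volume has zero variation in the direction $\mathcal L_V\ph_\infty$. So~\eqref{voleq} gives $\tau=0$.

Finally, suppose that $w=\ph_\infty-\bph$ is exact. Equation~\eqref{nearflow} gives $\Delta w=d(a(\ph_\infty)\nabla w)$. Pairing with $w$ and using~\eqref{hodgeeq}, we find $\|\delta w\|_{L^2}^2\le C\kappa_1\|\delta w\|_{L^2}^2$. We may assume that $\kappa_1$ was chosen with $C\kappa_1<1$, and then $w=0$.
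\end{proof}

\begin{cor}\label{ungaugecor}
Under the hypotheses of Proposition~\ref{longprop}, the Laplacian flow of $\ph_0$ exists for all time. It converges smoothly to $h^*\ph_\infty$, for a diffeomorphism $h$ isotopic to the identity.
\end{cor}

\begin{proof}
Let $u_t$ be the flow of the time-dependent field $-V(\ph(t))$. By~\eqref{deturckeq}, $u_t^*\ph(t)$ solves the Laplacian flow with initial value $\ph_0$.

The field $V_\infty=V(\ph_\infty)$ preserves $\ph_\infty$, since $\ph_\infty$ is stationary and torsion-free. So the flow $s_t$ of $-V_\infty$ consists of isometries of $g_{\ph_\infty}$. The isotopy $h_t=s_t^{-1}\circ u_t$ is generated by $s_t^*(V_\infty-V(\ph(t)))$, which decays exponentially in every $C^m$. Hence $h_t$ converges smoothly to a diffeomorphism $h$ isotopic to the identity, and
\begin{equation*}
u_t^*\ph(t)=h_t^*\big(\ph_\infty+s_t^*(\ph(t)-\ph_\infty)\big)\longrightarrow h^*\ph_\infty .\qedhere
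\end{equation*}
\end{proof}

\section{Stability and maximality of the volume}\label{mainsec}

We now combine the results of the last two sections.

\begin{thm}\label{flowthm}
Let $(M,\bg)$ be a closed Riemannian $7$-manifold with nonnegative scalar curvature. There is an $\eps>0$ with the following property. If $\ph$ is a closed \G-structure with $\|g_\ph-\bg\|_\infty\le\eps$, then the Laplacian flow of $\ph$ exists for all time and converges smoothly to a torsion-free \G-structure in $[\ph]$.
\end{thm}

\begin{proof}
Otherwise there are counterexamples $\ph_k$ with $g_{\ph_k}\to\bg$ uniformly. By~\eqref{disteq} and Proposition~\ref{compactprop}, a subsequence converges in $L^2$ to a torsion-free $\bph$ with metric $\bg$. We apply Section~\ref{flowsec} with this $\bph$. Lemma~\ref{etalemma} gives $\eta(\ph_k)\to0$ along the subsequence. So Corollary~\ref{ungaugecor} applies for large $k$, which is a contradiction.
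\end{proof}

\begin{rmk}
If $\bg$ is not the metric of a torsion-free \G-structure, the proof shows that no such $\ph$ exists when $\eps$ is small. This does not follow from the inequality $\Scal(g_\ph)\le0$ alone, since metrics of negative scalar curvature are $C^0$ dense~\cite{Lo}.
\end{rmk}

\begin{thm}\label{maxthm}
Let $\bph$ be a torsion-free \G-structure on a closed $7$-manifold, with metric $\bg$. There is an $\eps>0$ with the following property. Let $\ph\in[\bph]$ be a closed \G-structure with $\|g_\ph-\bg\|_\infty\le\eps$. Then the Laplacian flow of $\ph$ converges to $h^*\bph$ for a diffeomorphism $h$ isotopic to the identity, and
\begin{equation*}
\boxed{\;\Vol(\ph)\le\Vol(\bph).\;}
\end{equation*}
Equality holds if and only if $\ph$ is the pullback of $\bph$ by such a diffeomorphism. In particular, $\bph$ is a local maximum of the volume on its cohomology class in the $C^0$ topology.
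\end{thm}

\begin{proof}
The metric $\bg$ is scalar-flat by~\eqref{scaleq}. Suppose that the first assertion fails for a sequence $\ph_k\in[\bph]$ with $g_{\ph_k}\to\bg$. The limit given by Proposition~\ref{compactprop} is parallel and lies in $[\bph]$. It equals $\bph$, because harmonic representatives are unique. Lemma~\ref{etalemma}, the last statement of Proposition~\ref{longprop}, and Corollary~\ref{ungaugecor} now give a contradiction.

Integrating~\eqref{voleq} along the Laplacian flow $\ph(t)$ of $\ph$, we obtain
\begin{equation*}
\Vol(\bph)-\Vol(\ph)=\frac13\int_0^\infty\!\!\int_M|\tau|^2_{\ph(t)}\,\vol_{\ph(t)}\,dt\ \ge\ 0 .
\end{equation*}
If equality holds, then $\tau$ vanishes for all $t$. The flow is then constant, so $\ph=h^*\bph$. The converse is clear. The final assertion holds because $g_\ph$ depends continuously on the value of $\ph$ at each point.
\end{proof}

Our first corollary extends the uniqueness part of Joyce's local Torelli theorem~\cite{Joy} to a neighbourhood defined by the metric alone.

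\begin{cor}
With $\eps$ as in Theorem~\ref{maxthm}, every torsion-free $\ph\in[\bph]$ with $\|g_\ph-\bg\|_\infty\le\eps$ is isotopic to $\bph$.
\end{cor}

\begin{proof}
On a closed manifold, the Laplacian flow of a closed \G-structure is unique~\cite{BX}. So the flow of $\ph$ is constant, and it converges to $h^*\bph$.
\end{proof}

The second corollary is a local statement with an absolute constant.

\begin{cor}
Let $\sigma\in\OO_0$. There is an absolute $\eps>0$ with the following property. Suppose that $\alpha$ is a compactly supported $2$-form on $\R^7$, and that $\ph=\sigma+d\alpha$ is positive with $\|g_\ph-g_\sigma\|_\infty\le\eps$. Then $\int_{\R^7}(\vol_\ph-\vol_\sigma)\le0$.
\end{cor}

\begin{proof}
Rescale so that the support of $\alpha$ lies inside a fundamental domain of $\mathbb Z^7$. Then apply Theorem~\ref{maxthm} to $(\R^7/\mathbb Z^7,\sigma)$. The statement is invariant under $\mathrm O(7)$, so one choice of $\sigma$ suffices.
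\end{proof}

\begin{rmk}\label{examplesrmk}
Two examples on the flat torus show how much the hypothesis allows.

First, choose a nonzero constant $\gamma\in\Lambda^3_{27}$ with $dx^1\wedge\gamma=0$. One can take the product of $dx^1$ with a primitive $(1,1)$-form on the hyperplane $x^1=0$. For small fixed $c\ne0$, the forms $\sigma+c\cos(2\pi kx^1)\,\gamma$ satisfy the hypotheses of Theorem~\ref{maxthm} for every integer $k\ge1$. Their torsion is of order $k$.

Second, let $R(r)$ be a path in $\mathrm{SO}(7)$ which is constant near $r=0$ and is the identity for $r\ge\frac14$. The value $R(0)$ can be arbitrary, with $r|R'(r)|$ as small as we like. The pullback of $\sigma$ by $x\mapsto R(|x|)x$ then has a nearly Euclidean metric, but it need not be $C^0$ close to $\sigma$.
\end{rmk}

\appendix

\section{Review of Parabolic Estimates}

We record the standard parabolic theory used above. References are~\cite{Fr,LSU,Ta}.

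The semigroup $P_t$ commutes with $d$. For $0<t\le1$ and $j=0,1,2$, its kernel satisfies
\begin{equation}\label{kerneleq}
|\nabla_x^j\,p_t(x,y)|\le C\,t^{-(7+j)/2}\exp\big(-d(x,y)^2/Ct\big).
\end{equation}
Consequently
\begin{equation}\label{semigroupeq}
\|\nabla^jP_t\gamma\|_\infty\le C\,t^{-j/2}\,\|\gamma\|_\infty .
\end{equation}
A strongly parabolic quasilinear system on a closed manifold, with smooth initial data, has a unique smooth solution for a short time.

\begin{lemma}\label{regularitylemma}
If $\kappa_0$ is small enough, the following holds. Let $\ph$ be a smooth solution of~\eqref{floweq} on $[0,T)$ with $\dist(\ph,\OO)\le\kappa_0$ and $|\nabla\ph|\le\min(t,1)^{-1/2}$. Then
\begin{equation*}
|\nabla^m\ph|\le C_m\min(t,1)^{-m/2}\qquad\text{for all }m,
\end{equation*}
with $C_m$ independent of $\ph$ and $T$. If $T<\infty$, the solution extends smoothly past $T$.
\end{lemma}

\begin{proof}
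At a point $(x,t)$, take normal coordinates and rescale parabolically by a small fixed multiple of $\min(t,1)^{1/2}$. By Lemma~\ref{gaugelemma}, the components $u$ of $\ph$ satisfy, on a unit backward cylinder, a system
\begin{equation*}
\partial_tu-\bg^{ij}\partial_i\partial_ju=A^{ij}(y,u)\,\partial_i\partial_ju+B(y,u,\partial u).
\end{equation*}
Here $u$ and $\partial u$ are bounded, the coefficients are smooth with uniform bounds, and $|A|\le C\kappa_0$. For small $\kappa_0$, the term containing $A$ can be absorbed in the interior $W^{2,1}_p$ estimate for the heat equation with $p=10$. Since $p>7+2$, this bounds $u$ and $\partial u$ in a parabolic H\"older space on a smaller cylinder. The interior Schauder estimates for parabolic systems then bound all higher derivatives.

If $T<\infty$, these bounds give a smooth limit at time $T$, at which the system is still strongly parabolic. The solution can be restarted there.
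\end{proof}

\begin{thebibliography}{99}

\bibitem{Br} R. L. Bryant, \emph{Some remarks on $\mathrm G_2$-structures}, Proceedings of G\"okova Geometry-Topology Conference 2005, 75--109.

\bibitem{BX} R. L. Bryant and F. Xu, \emph{Laplacian flow for closed $\mathrm G_2$-structures: short time behavior}, arXiv:1101.2004.

\bibitem{CET} P. Constantin, W. E and E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. \textbf{165} (1994).

\bibitem{CDS} S. Conti, C. De Lellis and L. Sz\'ekelyhidi, \emph{$h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, Abel Symposia \textbf{7}, Springer, 2012.

\bibitem{Fr} A. Friedman, \emph{Partial Differential Equations of Parabolic Type}, Prentice-Hall, 1964.

\bibitem{Hi} N. Hitchin, \emph{The geometry of three-forms in six and seven dimensions}, arXiv:math/0010054.

\bibitem{Jo} F. John, \emph{Rotation and strain}, Comm. Pure Appl. Math. \textbf{14} (1961).

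\bibitem{JN} F. John and L. Nirenberg, \emph{On functions of bounded mean oscillation}, Comm. Pure Appl. Math. \textbf{14} (1961).

\bibitem{Joy} D. D. Joyce, \emph{Compact Manifolds with Special Holonomy}, Oxford University Press, 2000.

\bibitem{Ka} S. Karigiannis, \emph{Flows of $\mathrm G_2$-structures, I}, Q. J. Math. \textbf{60} (2009).

\bibitem{KL} H. Koch and T. Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. \textbf{16} (2012).

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem{Lo} J. Lohkamp, \emph{Curvature $h$-principles}, Ann. of Math. \textbf{142} (1995).

\bibitem{LW} J. D. Lotay and Y. Wei, \emph{Stability of torsion-free $\mathrm G_2$ structures along the Laplacian flow}, J. Differential Geom. \textbf{111} (2019).

\bibitem{Pi} S. T. Pindiprolu, \emph{Closed $\mathrm G_2$-structures with fixed metric: compactness and almost-abelian fibres}, arXiv:2611.26292.

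\bibitem{SSS} O. Schn\"urer, F. Schulze and M. Simon, \emph{Stability of Euclidean space under Ricci flow}, Comm. Anal. Geom. \textbf{16} (2008).

\bibitem{Si} M. Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. \textbf{10} (2002).

\bibitem{Ta} M. E. Taylor, \emph{Partial Differential Equations III}, Springer, 1996.

\bibitem{Wa} C. Wang, \emph{Well-posedness for the heat flow of harmonic maps and the liquid crystal flow with rough initial data}, Arch. Ration. Mech. Anal. \textbf{200} (2011).

\bibitem{XY} F. Xu and R. Ye, \emph{Existence, convergence and limit map of the Laplacian flow}, arXiv:0912.0074.

\end{thebibliography}

\end{document}
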